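\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lle}{\preccurlyeq}

\title[Fano varieties without tigers]{On Fano varieties without tigers in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exceptional Fano varieties (those without tigers) of any fixed dimension form finitely many families over $\Z$ once the characteristic is large enough. The same holds for pairs with standard coefficients. We assume no bound on the singularities or on the volume, and we use neither resolution of singularities nor the Minimal Model Program in positive characteristic. It follows that these varieties are globally $F$-regular, and that they have log resolutions which lift to characteristic zero.
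\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fano varieties with klt singularities do not form a bounded family, even in dimension two. Keel and M\textsuperscript{c}Kernan \cite{KM99} found that they should be divided into two classes, according to whether the anticanonical class contains a very singular divisor.

\begin{definition}\label{deftiger}
A \emph{log Fano pair} is a projective klt pair $(X,\Delta)$ such that $L=-(K_X+\Delta)$ is ample. For a prime divisor $E$ on or over $X$, let $a(E)$ be its log discrepancy and let
\[
\tau(E)=\sup\{\ord_E\Gamma \;:\; 0\leqslant\Gamma\sim_\Q L\}.
\]
We call $E$ a \emph{tiger} if $\tau(E)\geqslant a(E)$. A pair without tigers is also called \emph{exceptional}.
\end{definition}

For example, a pair whose $\alpha$-invariant is greater than one has no tigers. Unlike \cite{KM99}, we do not ask that the supremum be attained. This makes no difference in characteristic zero \cite[Theorem 1.7]{Bir21}, or wherever the Minimal Model Program is available.

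A tiger makes it possible to argue by adjunction and induction on the dimension. The varieties without tigers are the ones that such an induction cannot reach. In Lacini's classification of rank one log del Pezzo surfaces \cite{Lac24} they give an explicit list, and the surfaces on it lift to characteristic zero when $p>5$. Our main result says that a finite list, coming from characteristic zero, exists in every dimension.

Throughout the paper we fix $n\geqslant1$ and a set $I\subseteq[0,1)\cap\Q$ which contains $0$ and has no accumulation point other than possibly $1$. The main examples are $I=\{0\}$ and the standard coefficients $I=\{1-1/m\}$.

\begin{theorem}[Boundedness]\label{main}
There are an integer $p_0=p_0(n,I)$ and finitely many flat projective families of pairs $(\mathcal X_j,\mathcal D_j)\to T_j$, with $T_j$ integral and smooth of finite type over $\Z$, such that:
\begin{enumerate}
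\item Each family has a simultaneous log resolution, and its geometric generic fiber is a log Fano pair without tigers in characteristic zero.
\item Let $(X,\Delta)$ be an $n$-dimensional log Fano pair without tigers, with coefficients in $I$, over an algebraically closed field $k$ of characteristic $p>p_0$. Then $(X,\Delta)$ is the fiber over a $k$-point of some $T_j$.
\end{enumerate}
\end{theorem}

In particular the Cartier index and the volume of $-(K_X+\Delta)$ take finitely many values. Even the existence of a resolution of $X$ is part of the conclusion. The theorem also extends the lifting and vanishing theorems of \cite{Lac24}, for varieties without tigers, to all dimensions.

\begin{theorem}[Lifting and vanishing]\label{introlift}
After increasing $p_0$, every pair $(X,\Delta)$ as in Theorem \ref{main}(2) has the following properties.
\begin{enumerate}
\item It has a log resolution which, together with its exceptional divisors and the strict transform of $\Delta$, lifts to characteristic zero over a smooth base.
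\item It is globally $F$-regular. In particular $X$ is Cohen--Macaulay, and $H^j(X,K_X+D)=0$ for all $j>0$ and all ample $\Q$-Cartier Weil divisors $D$.
\end{enumerate}
\end{theorem}

There is a local consequence as well: in large characteristic, a singularity with an exceptional plt blow-up is strongly $F$-regular (Corollary \ref{local}).

The hypothesis on tigers cannot be dropped. If $E\subseteq\mathbb P^2$ is a smooth cubic, then $\tau(E)=a(E)$ for all the pairs $(\mathbb P^2,(1-1/m)E)$. These pairs are unbounded, and when $E$ is supersingular they are not globally $F$-regular for large $m$.

In characteristic zero, boundedness of exceptional Fano varieties is a theorem of Birkar \cite{Bir19}, and it is one of the two halves of his proof of the boundedness of complements. In positive characteristic, surfaces were studied in \cite{CTW17} and \cite{Lac24}. Threefolds in large characteristic were treated very recently by Liu \cite{Liu26} and Jiang \cite{Jia26}. They prove boundedness of complements and the Borisov--Alexeev--Borisov conjecture, from which the three-dimensional case of Theorem \ref{main} follows. Those proofs use resolution of singularities and the Minimal Model Program for threefolds. In arbitrary dimension, Luo \cite{Luo26} has proved boundedness for globally $F$-regular Fano varieties whose global $F$-signature is bounded below. To our knowledge, Theorem \ref{main} is new for every $n\geqslant4$. Our $p_0$ is not effective, and we prove nothing about varieties that have tigers.

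Birkar's proof uses resolutions, the Minimal Model Program and vanishing theorems at almost every step. None of these is available to us, so we argue differently. Consider a sequence of pairs whose characteristics tend to infinity. Suppose that $Q$ is a Weil divisor whose Seshadri constant at a general point is moderately large, and that $K+\Delta$ is bounded above by a tiny multiple of $Q$. By studying sections on $X\times X$ which vanish to high order along the diagonal, we construct a rational fibration. Its fibers have bounded degree, while its base carries a polarization with huge Seshadri constant.

Since the fibers are bounded they come from characteristic zero, and there we may use all the usual tools. Weak positivity shows that they cannot be of log general type. We apply this fact twice, with two different choices of $Q$. The first application bounds $a(E)-\tau(E)$ from below, and the second bounds the Seshadri constant of $-(K_X+\Delta)$ from below. After that, $X$ itself can be recovered from a bounded model.

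Several ingredients are borrowed. Extracting a fibration from base loci by differentiating sections goes back to \cite{EKL95}, \cite{HK03} and \cite{Nak05}; see also \cite{AI20}. The degree estimate is modelled on Faltings' product theorem. Hasse derivatives along the diagonal also appear in \cite{Jia26}. The idea of giving exceptional divisors coefficient one on a bounded model is from \cite{HMX13} and \cite{HMX14}, and the last step is close to \cite{HX15b}. The Frobenius techniques are credited in Appendix \ref{frobenius}.

The fibration is constructed in Section \ref{sectionfibration} and its fibers are studied in Section \ref{sectionfibers}. Section \ref{sectionnotigers} contains the proof of Theorem \ref{main}, and Section \ref{applications} its consequences. Appendix \ref{frobenius} collects four lemmas on Frobenius and on derivatives. Appendix \ref{limits} explains how bounded data pass to characteristic zero.

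\section{Notation}

We use the terminology of \cite{KM98} for singularities of pairs. Apart from generic fibers and their limits, varieties are defined over an algebraically closed field of characteristic $p>0$. We identify a prime divisor with its valuation, and we say that it \textbf{lies on} a normal variety if its center there is a divisor.

A smooth quasi-projective variety $U$ of dimension $n$ is \textbf{large} if it is birational to a normal projective variety $X$ all of whose prime divisors lie on $U$. A \textbf{model} of $U$ is any normal projective variety birational to $U$. For an $\mathbb R$-divisor $Q$ on $U$ we set
\[
H^0(Q)=\{f\in k(U)^*\;:\;\operatorname{div}f+Q\geqslant0\}\cup\{0\}.
\]
Take a model which dominates $X$ and contains every prime divisor of $U$, and give large coefficients to its remaining divisors. This identifies the spaces $H^0(mQ)$ with the sections of the multiples of a Weil divisor on a projective variety. Hence $\vol(Q)$ is finite, and $Q$ is \textbf{big} if $\vol(Q)>0$. We write $Q\lle Q'$ if $Q'-Q$ is $\Q$-linearly equivalent to an effective divisor.

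A \textbf{nef divisor} is a nef $\Q$-Cartier $\Q$-divisor $P$ on some model, identified with its pullbacks. It has a trace on $U$ and on every model. The relation $P\lle Q$ refers to the trace on $U$, and it implies $P^n\leqslant\vol(Q)$. The moving part of a linear system is a nef divisor. If $Q$ is big and $mP_m$ is the moving part of $|mQ|$, then $P_m^n\to\vol(Q)$ for divisible $m$, by Fujita approximation \cite[Theorem 3.5]{LM09}.

We write $\varepsilon(P,x)$ for the Seshadri constant of $P$ at a smooth point $x$. The \textbf{Seshadri constant} $\varepsilon(Q)$ is the supremum of the numbers $c$ such that some nef $P\lle Q$ has $\varepsilon(P,x)>c$ at general points $x$. It is positive when $Q$ is big.

\begin{lemma}\label{compare}
Let $Q$ be big and let $P,P'\lle Q$ be nef, with $P^n\geqslant\vol(Q)/2$. Then $2^{n+2}P-P'$ is big.
\end{lemma}
\begin{proof}
We have $nP^{n-1}\cdot P'\leqslant(P+P')^n\leqslant2^n\vol(Q)\leqslant2^{n+1}P^n$. Now apply Siu's criterion: for nef $P_1$ and $P_2$, the divisor $P_1-P_2$ is big if $P_1^n>nP_1^{n-1}\cdot P_2$.
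\end{proof}

We often use this together with the following remark. If $P$ and $P'$ are nef and $P-P'$ is big, then replacing $P'$ by $P$ does not decrease the degree of a product of nef divisors on a general member of a covering family.

From now on we work with \textbf{sequences} of objects indexed by $i\in\mathbb N$, defined over fields $k_i$ of characteristic $p_i\to\infty$. We fix a nonprincipal ultrafilter on $\mathbb N$ and usually drop the index $i$. Statements are meant for \textbf{almost all} $i$, that is, on a set belonging to the ultrafilter, and limits are taken along the ultrafilter. Thus a quantity taking finitely many values may be assumed constant. The letter $C$ denotes a positive constant independent of $i$, which may change from line to line.

\section{The fibration}\label{sectionfibration}

Here we attach a rational fibration with bounded fibers to a polarization that is large compared with the canonical class.

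\begin{definition}\label{admissible}
Consider a sequence of triples $(U,\Delta,Q)$, where $U$ is large of dimension $n$, $\Delta$ is a divisor on $U$ with coefficients in $I\cup\{1\}$, and $Q$ is an integral divisor. The sequence is \emph{admissible} if
\begin{enumerate}
\item $2n<\varepsilon(Q)\leqslant C$, and
\item $K_U+\Delta\lle\lambda Q$ for rational numbers $\lambda\geqslant0$ which tend to zero.
\end{enumerate}
\end{definition}

\begin{notation}\label{notation}
For an admissible sequence, $|K_U+Q|$ is birational by Lemma \ref{jets}. Let $M$ be its moving part. Choose sections $s_0,\dots,s_n$ such that the functions $z_j=s_j/s_0$ form a separating transcendence basis. Let $D_0\in|K_U+Q|$ and $M_0\in|M|$ be the divisors of $s_0$, and set
\[
R=\operatorname{div}(dz_1\wedge\dots\wedge dz_n)+(n+1)D_0,\qquad J=2(nD_0+R).
\]
Since $K_U\lle Q$, we have
\[
M\lle D_0\lle2Q,\qquad J\lle cQ,\quad\text{where } c=8n+6.
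\]
\end{notation}

\begin{proposition}\label{fibration}
Let $(U,\Delta,Q)$ be an admissible sequence. There are dominant rational maps $\pi\colon U\dashrightarrow Z$ to normal projective varieties, with geometrically integral generic fiber $F$ of dimension $d\geqslant1$, and nef divisors $H$ and $H_M$ on $Z$, such that:
\begin{enumerate}
\item $P^d\cdot F\leqslant C$ for every nef $P\lle Q$.
\item $\pi^*H\lle CQ$. If $\dim Z>0$, the Seshadri constant of $H$ at general points tends to infinity.
\item $\pi^*H_M\lle CQ$, and $H_M$ is a base point free Cartier divisor defining a generically finite morphism.
\end{enumerate}
If $\vol(Q)$ is bounded, we may take $Z$ to be a point.
\end{proposition}

By expanding a power of a sum, (1) also bounds mixed products of nef divisors $\lle CQ$ on $F$.

\begin{proof}
The last sentence is clear, so assume $\vol(Q)\to\infty$. We replace $Q$ by the linearly equivalent divisor $(n+2)D_0-R$. By Lemma \ref{derivatives}, the Hasse derivative $\partial^{[\alpha]}$ with respect to $z$ then maps $H^0(mQ)$ to $H^0(mQ+|\alpha|J)$.

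\textbf{Step 1: base loci along the diagonal.}
Let $\cO$ be the local ring of $U\times U$ at the generic point of the diagonal. It is regular of dimension $n$. For a positive integer $b$, let
\[
S_m(b)\subseteq H^0(mQ)\otimes H^0(mQ)\subseteq\cO
\]
be the space of elements of order at least $bm$. These spaces are the sections of the multiples of a divisor on the blow-up of the diagonal, which is a large variety.

An element lies in $S_m(b)$ exactly when its derivatives of order less than $bm$ in the second variable vanish on the diagonal. So $S_m(b)$ has codimension at most $(bm)^nh^0(2mQ+bmJ)$. For fixed $b$ this gives
\begin{equation}\label{volumedrop}
\vol S_\bullet(b)\geqslant\binom{2n}{n}\vol(Q)^2-C\vol(Q)>0 .
\end{equation}

Let $\mathbf B_b\subsetneq\operatorname{Spec}\cO$ be the common zero locus of all the $S_m(b)$. These loci increase with $b$. Hence there are $b_0$ and $d<n$ such that $\dim\mathbf B_b=d$ for each fixed $b\geqslant b_0$ and almost all $i$. Let $\cV$ be a $d$-dimensional component of $\mathbf B_{b_0}$. It is then a component of $\mathbf B_{b_1}$, where $b_1=(1+c)b_0+1$.

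We claim that every $s\in S_m(b_1)$ has order greater than $m$ along $\cV$. Otherwise some derivative $s'$ of $s$, of order at most $m$ in the $2n$ variables, does not vanish on $\cV$. It lies in $H^0(mQ+mJ)^{\otimes2}$ and has order at least $(b_1-1)m$ along the diagonal. Choose $l>0$ and a nonzero $g\in H^0(l(cQ-J))$. Then $(g\otimes g)^m(s')^l$ belongs to $S_{lm(1+c)}(b_0)$. It does not vanish on $\cV$, since $g\otimes g$ is a unit of $\cO$. This is a contradiction.

\textbf{Step 2: the degree of $\cV$.}
For each $i$ choose $m$ large and divisible, and let $mP$ be the moving part of $|mQ|$. We may assume that:
\begin{itemize}
\item $|mP|$ is birational, $P^n\geqslant\vol(Q)/2$, and $\varepsilon(P,x)>1$ for general $x$;
\item $S_m(b)$ cuts out $\mathbf B_b$ for every $b\leqslant i$;
\item the moving part $mP'$ of $S_m(b_1)$ satisfies $(P')^{2n}\geqslant\vol S_\bullet(b_1)-1$.
\end{itemize}
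Let $W$ be a model on which $P$ and $M$ are defined. We now regard $\cV$ as a subvariety of $W\times W$ of dimension $n+d$ which contains the diagonal. Subscripts $1$ and $2$ denote pullbacks from the two factors.

Let $\mathfrak b$ be the base ideal of $S_m(b_1)$ in $m(P_1+P_2)$. On its blow-up, $P_1+P_2=P'+\cE$ with $\cE$ effective. At the generic point of $\cV$ the ideal $\mathfrak b$ is primary, and its multiplicity $e$ is at least $m^{n-d}$ by Step 1. Keeping one term of the telescoping sum, and only the components of $\cE$ that dominate $\cV$, we find
\begin{align*}
(P_1+P_2)^{2n}-(P')^{2n}&\geqslant\cE\cdot(P_1+P_2)^{n+d}\cdot(P')^{n-d-1}\\
&\geqslant\frac{e}{m^{n-d}}\,(P_1+P_2)^{n+d}\cdot\cV .
\end{align*}
By \eqref{volumedrop} the left hand side is at most $C\vol(Q)$. Therefore
\begin{equation}\label{degreeV}
P_1^n\cdot P_2^d\cdot\cV\leqslant CP^n,\qquad P_1^{n-1}\cdot P_2^{d+1}\cdot\cV\leqslant CP^n .
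\end{equation}
Since $\cV$ dominates the second factor, Lemma \ref{compare} allows us to replace $P_2$ here by the pullback of any nef divisor $\lle CQ$.

Let $V$ be the generic fiber of the first projection $\cV\to W$, and let $V_x\subseteq W$ be the fiber over a general point $x$. By \eqref{degreeV}, every nef divisor $\lle CQ$ has bounded degree on $V$. The geometric multiplicity of $V$ is a power of $p$ which divides the bounded positive integer $M^d\cdot V$. Hence $V$ is geometrically reduced. Its geometric components are conjugate and the diagonal gives a rational point, so every component of $V_x$ passes through $x$.

\textbf{Step 3: larger subvarieties have large degree.}
Choose integers $b=b_i\leqslant i$, tending to infinity, such that $\dim\mathbf B_b=d$. For general $x$, the elements of $S_m(b)$ restrict on $\{x\}\times W$ to sections of $mP$ which vanish to order at least $bm$ at $x$. Their common zero locus has dimension at most $d$ at $x$.

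Since $\varepsilon(P,x)\leqslant C<b$, there is a curve through $x$ on which all these sections vanish. Thus $d\geqslant1$. Next, let $V^+$ be any subvariety of dimension $d+1$ through $x$. One of the sections does not vanish on $V^+$. Intersecting with it and using $\varepsilon(P,x)>1$, we obtain
\begin{equation}\label{maximal}
P^{d+1}\cdot V^+\geqslant b\,\mult_xV^+ .
\end{equation}

\textbf{Step 4: the varieties $V_x$ are fibers.}
Let $G$ be either $mP$ or $M$. Send $x$ to the Chow form of the image of $V_x$ under $|G|$. This defines a dominant rational map $\pi_G\colon U\dashrightarrow Z_G$ onto a projective variety with a hyperplane class $H_G$. The degree of $H_G$ on a curve is the degree of the $(d+1)$-cycle swept out by the corresponding family. Put $H=H_{mP}/m^{d+1}$ and $\pi=\pi_{mP}$. Taking a general complete intersection curve and using \eqref{degreeV}, we get
\[
\pi^*H\cdot P^{n-1}\leqslant CP^n,\qquad\pi_M^*H_M\cdot P^{n-1}\leqslant CP^n .
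\]
By Siu's criterion $CP-\pi^*H$ and $CP-\pi_M^*H_M$ are big. In particular both pullbacks are $\lle CQ$.

Suppose that $\pi$ is not constant on some component of a general $V_x$. Cut that component by $d-1$ general members of $|M|$. We obtain a curve through a general point $y$ of $W$ which is not contracted by $\pi$ and has bounded $\pi^*H$-degree. The cycles parametrized by this curve sweep out a subvariety of dimension $d+1$ through $y$, of bounded $P$-degree. This contradicts \eqref{maximal}.

So $\pi$ is constant on $V_x$. Conversely, the fiber of $\pi$ through $x$ is contained in $V_x$, because $y\in V_y$. The maps $\pi$ and $\pi_M$ have the same general fibers, since either Chow form determines $V_x$. Let $Z$ be a normal projective model of the algebraic closure of $k(Z_{mP})$ in $k(U)$, chosen to dominate $Z_{mP}$ and $Z_M$. We pull $H$ and $H_M$ back to $Z$, and write $\pi$ for the map to $Z$.

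The generic fiber $F\subseteq W_{k(Z)}$ is geometrically irreducible of dimension $d$, and $V$ is the reduction of $F_{k(U)}$. Consider the smallest field of definition of the reduced geometric generic fiber. It is purely inseparable over $k(Z)$, and it is contained in $k(U)$ because $V$ is geometrically reduced. So it equals $k(Z)$, and $F$ is geometrically integral.

Only the statement on the Seshadri constant of $H$ is left. The map $\pi$ is smooth at a general point $x$. Let $\gamma$ be a curve through $\pi(x)$. Near $x$ its preimage has pure dimension $d+1$ and multiplicity $\mult_{\pi(x)}\gamma$, and it is part of the cycle swept out over $\gamma$. Hence \eqref{maximal} gives $H\cdot\gamma\geqslant b\,\mult_{\pi(x)}\gamma$.
\end{proof}

\section{The fibers}\label{sectionfibers}

Throughout this section $(U,\Delta,Q)$ is an admissible sequence and $\pi$ is as in Proposition \ref{fibration}. Let $K_\infty$ be the ultraproduct of the fields $k_i(Z_i)$. It has characteristic zero, and objects over $K_\infty$ have specializations over these fields (see Appendix \ref{limits}). A prime divisor on a model of the generic fiber is a valuation of $k(U)$, so we may ask whether it lies on $U$.

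\subsection{A bounded model}

\begin{proposition}\label{model}
There is a smooth projective variety $F_\infty$ over $K_\infty$, with a simple normal crossings divisor $\Sigma$, whose specializations $F$ are models of the generic fibers of $\pi$ and satisfy the following.
\begin{enumerate}
\item A prime divisor of $F$ which does not lie on $U$, or which is a component of $\Delta+D_0$, is a component of $\Sigma$.
\item The restriction of $M_0$ to $F$ is the specialization of a nef and big effective Cartier divisor on $F_\infty$ supported on $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be the normalization of the image of $U$ under the pair of linear systems $|M|$ and $|H_M|$. It is a model of $U$ on which $G=M+\pi^*H_M$ is ample and base point free. Let $\Sigma_Y$ be the sum of the prime divisors of $Y$ that do not lie on $U$ or are components of $\Delta+D_0$.

Take a model $W\to Y$ containing every prime divisor of $U$, and let $\Sigma_W$ be the strict transform of $\Sigma_Y$. By Lemma \ref{poles} there are a section of $K_W+\Sigma_W+(n+1)G$ vanishing on no component of $\Sigma_W$, and a nonzero section of $K_W+(n+1)G$. Their ratio $\varphi$ has a pole along every component of $\Sigma_Y$. On $U$ both are sections of
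\[
K_U+\Supp(\Delta+D_0)+(n+1)G .
\]
This divisor is $\lle CQ$. Indeed, $-K_U\lle Q$ gives $\Delta\lle2Q$, and the nonzero elements of $I$ are bounded away from zero. So the pencil defined by $\varphi$ has bounded degree on the generic fiber, by Proposition \ref{fibration}(1).

The generic fiber of $Y$ is the normalization of the image $\overline F$ of the generic fiber under $|M|$. The variety $\overline F$ is geometrically integral of bounded degree, so it spans a projective space of bounded dimension. We have just seen that the image of $\Sigma_Y$ in $\overline F$ has bounded degree. It therefore lies on a hypersurface of bounded degree which does not contain $\overline F$. Thus $\overline F$, this hypersurface and the hyperplane $s_0=0$ are specializations of objects over $K_\infty$. Let $F_\infty$ be a log resolution of these objects, and let $\Sigma$ consist of the exceptional divisors and the preimages of the hypersurface and the hyperplane.
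\end{proof}

The conclusions are preserved if we blow up strata of $\Sigma$ and replace $\Sigma$ by its preimage.

\begin{notation}
Let $\Lambda=\Lambda_i$ be the following boundary on $F$. A prime divisor lying on $U$ has the same coefficient as in $\Delta$, and every other prime divisor has coefficient one. Since $\Lambda$ is supported on $\Sigma$, we may also regard it as a divisor on $F_\infty$. For a divisor $D$ on $U$, we write $D|_F$ for the divisor on $F$ which agrees with $D$ along the prime divisors lying on $U$ and is zero elsewhere.
\end{notation}

\subsection{The fibers are not of log general type}

We need the following result in characteristic zero (see \cite{HMX14} and \cite[Theorem 8.1]{BZ16}). Given a dimension and a set satisfying the descending chain condition, there is a rational number $\beta\in(0,1)$ with this property: if a projective log canonical pair $(F,\Lambda)$ of that dimension has coefficients in that set and $K_F+\Lambda$ is big, then $K_F+\beta\Lambda$ is big.

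\begin{proposition}\label{notbig}
The model in Proposition \ref{model} can be chosen so that $K_{F_\infty}+\Lambda_i$ is not big, for almost all $i$.
\end{proposition}

\begin{proof}
Let $\beta$ correspond to $d$ and $I\cup\{1\}$. Start with any model $(F^0_\infty,\Sigma^0)$ as in Proposition \ref{model}. Blow up strata until the log pullback $\Psi$ of $\beta\Sigma^0$ has a positive part $\Psi^+$ with disjoint components \cite[Proposition 2.36]{KM98}. This is our $F_\infty$. Suppose that $K_{F_\infty}+\Lambda_i$ is big for almost all $i$.

\textbf{Step 1: a fixed boundary.}
The divisor $K_{F_\infty}+\beta\Lambda_i$ is big. Sections of its multiples push forward to sections of multiples of $K_{F^0_\infty}+\beta\Sigma^0$, so they are also sections of multiples of $K_{F_\infty}+\Psi$. Hence $K_{F_\infty}+\Theta_i$ is big, where $\Theta_i=\min(\Psi^+,\beta\Lambda_i)$.

The $\Theta_i$ have a fixed finite set of components, and their coefficients satisfy the descending chain condition. So only finitely many of them are minimal. One of these, say $\Theta$, satisfies $\Theta\leqslant\Theta_i\leqslant\Lambda_i$ for almost all $i$.

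Let $(F^c_\infty,\Theta^c)$ be the canonical model of the klt pair $(F_\infty,\Theta)$ \cite{BCHM10}. Its specialization $(F^c,\Theta^c)$ is the canonical model of $(F,\Theta)$. It is geometrically strongly $F$-regular by (B3) in Appendix \ref{limits}, and its Cartier index is prime to $p$.

A section of $m(K_{F^c}+\Theta^c)$ is a pluricanonical form on $F$ with poles bounded by $m\Theta$. It has no pole along a divisor exceptional over $F$, because $\Theta$ is a boundary with smooth support. Since $\Theta\leqslant\Lambda$, its poles along the horizontal prime divisors of $U$ are bounded by $m\Delta$.

\textbf{Step 2: weak positivity.}
We claim that there are nef divisors $P$ with
\begin{equation}\label{smallP}
P^d\cdot F=\vol(K_{F_\infty}+\Theta)>0,\qquad P\lle\lambda'Q,\qquad\lambda'\to0 .
\end{equation}
This will contradict Proposition \ref{fibration}(1). If $Z$ is a point, take $P=K_{F^c}+\Theta^c$; then $P\lle K_U+\Delta$ by Step 1.

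Otherwise, replace $Z$ by a higher model on which every vertical prime divisor of $U$ dominates a divisor. Weil divisors on $Z$ can then be pulled back to $U$. Choose a model $f\colon W\to Z$ of $U$ with generic fiber $F^c$. After finitely many normalized blow-ups with vertical centers, every vertical prime divisor of $U$ lies on $W$ \cite[Lemma 2.45]{KM98}.

Apply Lemma \ref{positivity} to the closure of $\Theta^c$, a very ample divisor $G$ on $Z$, and a rational $\eta>0$. Composing with the multiplication map $\Fr^{e*}\cE_m\to\cE_{qm}$, we obtain a linear system of rational sections of
\[
qm(K_W+\Theta^c-f^*K_Z)+bf^*G,\qquad 0\leqslant b\leqslant\eta q .
\]
It is regular and base point free on $F^c$, and regular along every divisor that dominates a divisor of $Z$. Let $qmP$ be its moving part. Then $P$ restricts to $K_{F^c}+\Theta^c$ on the generic fiber, and Step 1 gives
\[
P\lle K_U+\Delta-\pi^*K_Z+\eta\,\pi^*G .
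\]

By Proposition \ref{fibration}(2) and Lemma \ref{jets}(1), the divisor $K_Z+\mu H$ is big for some rational numbers $\mu\to0$. So $-\pi^*K_Z\lle C\mu Q$. Since $Q$ is big, for each $i$ we can choose $\eta$ with $\eta\,\pi^*G\lle Q/i$. Together with $K_U+\Delta\lle\lambda Q$, this proves \eqref{smallP}.
\end{proof}

We will use the proposition in the following form, which involves only numerical relations in characteristic $p$.

\begin{corollary}\label{criterion}
Let $F$ be as in Proposition \ref{notbig}. For almost all $i$, the following two statements do not both hold.
\begin{enumerate}
\item $K_F+\Lambda\equiv\sum c_DD$, where $D$ runs over the components of $\lfloor\Lambda\rfloor$ and every $c_D$ is positive.
\item $Q|_F$ is numerically equivalent to an $\mathbb R$-divisor supported on $\lfloor\Lambda\rfloor$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose both hold. Modulo components of $\lfloor\Lambda\rfloor$ we have $D_0|_F\equiv K_F+Q|_F\equiv-\Lambda$. So $D_0|_F+\Lambda$ is numerically equivalent to a divisor supported on $\lfloor\Lambda\rfloor$. By (B2), this relation and the one in (1) also hold on $F_\infty$.

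The support of the effective divisor $D_0|_F+\Lambda$ contains that of $M_0$, so this divisor is big on $F_\infty$. Hence $\lfloor\Lambda\rfloor$ is big, and by (1) so is $K_{F_\infty}+\Lambda$. This contradicts Proposition \ref{notbig}.
\end{proof}

\section{Fano varieties without tigers}\label{sectionnotigers}

In this section $(X,\Delta)$ is a sequence of $n$-dimensional log Fano pairs without tigers, with coefficients in $I$ and with $p\to\infty$. We set $L=-(K_X+\Delta)$. If $F$ is a model of a generic fiber as above, let $L_F$ be the trace on $F$ of the nef divisor $L$. By the definition of log discrepancy,
\begin{equation}\label{crepant}
K_F+\sum_D(1-a(D))D\equiv-L_F ,
\end{equation}
where $D$ runs over the prime divisors of $F$.

\subsection{No divisor is close to being a tiger}

\begin{proposition}\label{gap}
There is $\epsilon>0$ such that, for almost all $i$, every prime divisor $E$ on or over $X$ satisfies $a(E)-\tau(E)\geqslant\epsilon$.
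\end{proposition}

\begin{proof}
Otherwise there are divisors $E$ for which the positive numbers $\delta=a(E)-\tau(E)$ tend to zero. Write $\tau=\tau(E)$. Let $U$ be a large variety whose prime divisors are those of $X$ together with $E$. Let $\Delta^\circ$ be the strict transform of $\Delta$ with $E$ removed. On $U$ we have
\[
N:=L-\tau E=-(K_U+\Delta^\circ+(1-\delta)E).
\]
The divisor $N+\theta E$ is big for $\theta>0$ and is not big for $\theta<0$.

For a prime divisor $D$ on or over $X$ and for $s<\tau$, put
\[
\sigma_s(D)=\inf\{\ord_D\Gamma\;:\;0\leqslant\Gamma\sim_\Q L,\ \ord_E\Gamma\geqslant s\}.
\]
Let $\sigma(D)$ be the increasing limit of $\sigma_s(D)$ as $s\to\tau$. Since there are no tigers,
\begin{equation}\label{sigma}
\sigma(D)\leqslant\tau(D)<a(D).
\end{equation}
On a given model only finitely many $D$ have $\sigma(D)>0$. This is the finiteness of the negative part of a pseudo-effective divisor \cite[III.1.11]{Nak04}, whose proof is characteristic free: apply it on a regular alteration and take norms.

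Let $\Delta'$ be the boundary on $U$ with coefficient one along each $D$ with $\sigma(D)>0$, and with the coefficients of $\Delta$ elsewhere. In particular $E$ has coefficient one.

\textbf{Step 1: admissible polarizations.}
For a multiple $r>4$ of the Cartier index of $L$, consider the big integral divisor
\[
Q^{(r)}=rL-(\lfloor r\tau\rfloor-1)E=rN+\theta E,\qquad1\leqslant\theta<2 .
\]
If $r'\geqslant r$ then $Q^{(r)}\lle2Q^{(r')}$, because the difference is big.

We have $\varepsilon(Q^{(r)})\leqslant8n$. If not, Lemma \ref{jets}(1) would show that
\[
K_U+\tfrac14Q^{(r)}=(\tfrac r4-1)N+(\tfrac\theta4-1+\delta)E-\Delta^\circ
\]
is big, which is false when $\delta<1/2$. Let $e=\sup_r\varepsilon(Q^{(r)})$. Then $\varepsilon(Q^{(r)})>e/4$ for all large $r$. Choose an integer $t=t_i$ with $8n\leqslant te\leqslant16n$. For all large $r$ we get $2n<\varepsilon(tQ^{(r)})\leqslant16n$.

Next choose a rational $\lambda\in[2\delta,3\delta]$, and let $\Xi=\lfloor\Delta'\rfloor-E$. Then
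\[
\lambda Q^{(r)}-(K_U+\Delta')\geqslant(\lambda r+1)(L-sE)-\Xi,\qquad s=\tau-\frac{\lambda\theta-\delta}{\lambda r+1}.
\]
For fixed $i$ and $r\to\infty$, the number $s$ tends to $\tau$ from below. So for large $r$ we have $(\lambda r+1)\sigma_s(D)\geqslant1$ for every component $D$ of $\Xi$, and hence $K_U+\Delta'\lle\lambda Q^{(r)}$.

Thus $(U,\Delta',tQ^{(r)})$ is admissible for every sufficiently large choice of $r=r_i$. Among all such choices, and all fibrations given by Proposition \ref{fibration}, take one for which $d$ is smallest. Let $Q$, $M$, $\pi$, $H$, $F$ and $\Lambda$ be the corresponding data.

\textbf{Step 2: increasing $r$ does not change the fibration.}
Let $r'_i\geqslant r_i$ be another choice, with data $Q'$, $M'$ and $\pi'$. Then $\pi^*H\lle CQ'$. So a curve cut on a general fiber of $\pi'$ by general members of $|M'|$ has bounded $\pi^*H$-degree. By Proposition \ref{fibration}(2) it is contracted by $\pi$. Hence the fibers of $\pi'$ lie in those of $\pi$, and by the minimality of $d$ the two fibrations agree.

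Since $M\lle4Q'$, it follows that $P\cdot M^{d-1}\cdot F$ is bounded for nef $P\lle Q'$. The sequence $r_i'$ was arbitrary. Therefore, for almost all $i$, there is a number $C_i$ such that
\begin{equation}\label{uniform}
P\cdot M^{d-1}\cdot F\leqslant C_i\quad\text{for all }r'\geqslant r_i\text{ and all nef }P\lle Q^{(r')}.
\end{equation}
Indeed, otherwise we could choose $r'_i$ so as to make this degree greater than $i$.

\textbf{Step 3: conclusion.}
Fix such an $i$, and take a rational $s$ with $0<\tau-s\leqslant1/r'$. Then $L-sE\leqslant Q^{(r')}/r'$. Write $mL=mP+m\Phi$, where $mP$ is the moving part of $|m(L-sE)|$ and $m\Phi$ is the fixed part of this system viewed inside $|mL|$. By \eqref{uniform}, $P\cdot M^{d-1}\cdot F\leqslant C_i/r'$. As $M$ is big on $F$, the numerical class of the trace of $P$ on $F$ tends to zero as $r'\to\infty$, uniformly in $m$.

For divisible $m\to\infty$ the coefficients of $\Phi$ tend to $\sigma_s$. Letting $r'\to\infty$ and $s\to\tau$, we conclude that
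\[
L_F\equiv\sum_D\sigma(D)D .
\]
The right hand side is supported on $\lfloor\Lambda\rfloor$, so condition (2) of Corollary \ref{criterion} holds. If $D$ is not a component of $\lfloor\Lambda\rfloor$, then its coefficient in $\Lambda$ is $1-a(D)$ and $\sigma(D)=0$. So \eqref{crepant} gives
\[
K_F+\Lambda\equiv\sum_{D\subseteq\lfloor\Lambda\rfloor}(a(D)-\sigma(D))D .
\]
By \eqref{sigma}, condition (1) holds as well. This is a contradiction.
\end{proof}

In particular the coefficients of $\Delta$ are at most $1-\epsilon$, so they lie in a finite set. From now on $r$ denotes a fixed positive integer such that $r\Delta$ is integral.

\subsection{The Seshadri constant}

\begin{proposition}\label{seshadri}
The Seshadri constant $\varepsilon(L)$ is bounded away from zero.
\end{proposition}

\begin{proof}
Suppose $\varepsilon(L)\to0$, and let $U$ be the smooth locus of $X$. Choose multiples $t\to\infty$ of $r$ with $2n<\varepsilon(tL)\leqslant2n+1$. The sequence $(U,\Delta,tL)$ is admissible. The boundary $\Lambda$ has finitely many possible coefficients, so it does not depend on $i$.

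By \eqref{crepant}, the class of $L_F$ lies in the fixed finite dimensional space spanned by $K_F$ and the components of $\Sigma$, and
\begin{equation}\label{second}
K_F+\Lambda\equiv\sum_{D\subseteq\lfloor\Lambda\rfloor}a(D)D-L_F .
\end{equation}
Proposition \ref{fibration}(1) gives $L\cdot M^{d-1}\cdot F\leqslant C/t$. Since $M$ is big on $F_\infty$, the same bound holds with $M^{d-1}$ replaced by any product of fixed ample divisors. So the class of $L_F$ tends to zero, by (B2).

Let $\mathcal N$ be the span of the components of $\lfloor\Lambda\rfloor$. By \eqref{second}, the fixed class $K_F+\Lambda$ is arbitrarily close to $\mathcal N$, so it lies in $\mathcal N$. Hence $L_F\in\mathcal N$, which is condition (2) of Corollary \ref{criterion}. We may then write $L_F\equiv\sum_{D\subseteq\lfloor\Lambda\rfloor}\gamma_DD$ with $\gamma_D\to0$. As $a(D)\geqslant\epsilon$, the relation \eqref{second} gives condition (1). This is a contradiction.
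\end{proof}

\subsection{Boundedness}

\begin{proposition}\label{limit}
The pairs $(X,\Delta)$ are the specializations of a log Fano pair $(X_\infty,\Delta_\infty)$ without tigers over the ultraproduct of the fields $k_i$.
\end{proposition}

\begin{proof}
The blow-up $E$ of a general point has $(L^n)^{1/n}\leqslant\tau(E)<n$. So the volume of $L$, and with it $\varepsilon(L)$, is bounded above. Let $U$ be the smooth locus of $X$. By Proposition \ref{seshadri} there is a fixed multiple $t\geqslant2$ of $r$ such that $(U,\Delta,tL)$ is admissible. We take $Z$ to be a point, so that the variety $F$ of Proposition \ref{model} is birational to $X$.

Set
\[
\Gamma=\frac{D_0+\Delta}{t-1}\sim_\Q L,\qquad B=\Delta+\Gamma .
\]
The pair $(X,B)$ is klt because there are no tigers, and $r(t-1)(K_X+B)\sim0$. Let $B_F=B_F^+-B_F^-$ be the divisor on $F$ which is crepant to $B$. It is supported on $\Sigma$. Its coefficients are less than one and have bounded denominators, and they are bounded below since $K_F+B_F\equiv0$. So $B_F$ does not depend on $i$, and $K_{F_\infty}+B_F\sim_\Q0$.

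Blow up strata of $\Sigma$ until the components of $B_F^+$ are disjoint. Every divisor exceptional over $F$ now has log discrepancy greater than one for $(X,B)$. Hence every prime divisor of $X$ lies on $F$. Let $\Xi\leqslant\Sigma$ be the sum of the prime divisors of $F$ which do not lie on $X$. Let $\Gamma_F$ be the strict transform of $\Gamma$, and let $\Gamma^*$ be the trace on $F$ of the pullback of $\Gamma$. The effective divisor $\Gamma^*$ has bounded degree, so it has bounded coefficients. Thus $\Xi$, $\Gamma_F$ and the strict transform of $\Delta$ do not depend on $i$.

Choose fixed rational numbers $0<\eta'\ll\eta\ll1$ such that the boundary $\Theta=B_F^++\eta\,\Xi+\eta'\Gamma_F$ is klt and
\[
G:=B_F^-+\eta\,\Xi+\eta'\Gamma_F\geqslant\eta'\Gamma^* .
\]
Then $G\sim_\Q K_F+\Theta$, and the pushforward of $G$ to $X$ is $\eta'\Gamma$. Consequently
\begin{equation}\label{ring}
H^0(F,mG)=H^0(X,m\eta'\Gamma)\quad\text{for all divisible }m .
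\end{equation}

The support of $G$ contains that of $M_0$, so $G$ is big on $F_\infty$. By \cite{BCHM10} the pair $(F_\infty,\Theta)$ has a canonical model $X_\infty$. On a common resolution, the pullback of $G$ is the pullback of an ample divisor on $X_\infty$ plus an effective exceptional divisor. This description specializes. So the specialization of $X_\infty$ is the Proj of the section ring of $G$ on $F$, which is $X$ by \eqref{ring}.

In particular $F_\infty\dashrightarrow X_\infty$ contracts exactly $\Xi$. Let $\Delta_\infty$ and $\Gamma_\infty$ be the images of the strict transforms of $\Delta$ and $\Gamma$. Then $\Gamma_\infty$ is ample, and $(X_\infty,\Delta_\infty+\Gamma_\infty)$ is crepant to $(F_\infty,B_F)$. So $(X_\infty,\Delta_\infty)$ is a log Fano pair. If it had a tiger, then by \cite[Theorem 1.7]{Bir21} it would become non-klt after adding some effective $\Q$-divisor in the class of $-(K_{X_\infty}+\Delta_\infty)$. Specializing that divisor, together with a log resolution, would give a tiger for $(X,\Delta)$.
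\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider all flat projective families of pairs which satisfy (1) and whose base is integral and smooth of finite type over $\Z$. There are countably many up to isomorphism, and we enumerate them. If the theorem were false, then for every $i$ there would be a pair $(X_i,\Delta_i)$ as in (2), in characteristic $p_i>i$, which is a fiber of none of the first $i$ families.

Apply Proposition \ref{limit}, choose a log resolution of $(X_\infty,\Delta_\infty)$, and spread everything out as in Appendix \ref{limits}. We obtain one family of our list which has $(X_i,\Delta_i)$ as a fiber for infinitely many $i$. This is a contradiction.
\end{proof}

\section{Applications}\label{applications}

\subsection{Lifting and vanishing}

Following \cite{CTW17}, a smooth variety over $k$ with a simple normal crossings divisor \emph{lifts to characteristic zero over a smooth base} if it is the fiber over a $k$-point of a smooth family, with a relative simple normal crossings divisor, whose base is smooth over $\Z$.

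\begin{proof}[Proof of Theorem \ref{introlift}]
Part (1) is given by the simultaneous log resolutions in Theorem \ref{main}.

Suppose that global $F$-regularity fails for a sequence of pairs with $p\to\infty$, and let $(X_\infty,\Delta_\infty)$ be as in Proposition \ref{limit}. The projective cone over this pair, taken with respect to a large multiple of $-(K_{X_\infty}+\Delta_\infty)$, is klt. By (B3) the cone over $(X_i,\Delta_i)$ is strongly $F$-regular for almost all $i$. This is equivalent to the global $F$-regularity of $(X_i,\Delta_i)$ \cite[Proposition 5.3]{SS10}, a contradiction.

Strongly $F$-regular rings are Cohen--Macaulay. Finally, a Frobenius splitting makes $\cO_X(K_X+D)$ a direct summand of $\Fr^e_*\cO_X(K_X+p^eD)$, which has no higher cohomology for large $e$ by Serre vanishing.
\end{proof}

\subsection{Exceptional singularities}

Let $x$ be a closed point of a normal variety $X$. A \emph{plt blow-up} of $x$ is a projective birational morphism $Y\to X$ whose exceptional locus is a prime divisor $S$ lying over $x$, such that $(Y,S)$ is plt and $-(K_Y+S)$ is relatively ample. The normalization of $S$, with its different, is a log Fano pair with standard coefficients \cite[Chapters 3 and 4]{Kol13}. We call the blow-up \emph{exceptional} if this pair has no tigers.

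\begin{corollary}\label{local}
For every $n\geqslant2$ there is $p_1$ with the following property. If an $n$-dimensional singularity in characteristic $p>p_1$ has an exceptional plt blow-up, then it is strongly $F$-regular, and hence Cohen--Macaulay.
\end{corollary}

\begin{proof}
The normalization of $S$, with its different, is globally $F$-regular by Theorem \ref{introlift}. By inversion of adjunction \cite[Lemma 2.10]{HW19}, the pair $(Y,S)$ is purely globally $F$-regular over a neighborhood of $x$. The splittings push forward to $X$ \cite[Lemma 2.12]{HX15a}.
\end{proof}

\appendix

\section{Frobenius and derivatives}\label{frobenius}

In this appendix the characteristic $p$ is fixed and arbitrary. We write $\Fr$ for the absolute Frobenius morphism and $q=p^e$. Part (2) of the first lemma is the argument of Musta\c{t}\u{a} and Schwede \cite{MS14}.

\begin{lemma}\label{jets}
Let $Q$ be a $\Q$-divisor on a large variety $U$ of dimension $n\geqslant1$.
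\begin{enumerate}
\item If $\varepsilon(Q)>n$, then $K_U+2Q$ is big.
\item If $Q$ is integral and $\varepsilon(Q)>2n$, then $|K_U+Q|$ is birational.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model $W$ containing every prime divisor of $U$. We may choose an ample $\Q$-divisor $P$ on $W$, with $P\leqslant Q$ on $U$, whose Seshadri constant at general points satisfies the same inequality as $\varepsilon(Q)$.

(1) For large $q$ the sections of $\lfloor qP\rfloor$ generate $nq$-jets at a general point $x$, by Serre vanishing on the blow-up. Since $\mathfrak m_x^{nq}\subseteq\mathfrak m_x^{[q]}$, the sheaf $\Fr^e_*\cO(\lfloor qP\rfloor)$ is generated at $x$. So its determinant is effective.

On the smooth locus of $W$ we have $c_1(\Fr^e_*\cO(D))=c_1(\Fr^e_*\cO)+q^{n-1}D$, and the dual of $\Fr^e_*\cO$ is $\Fr^e_*\cO((1-q)K_W)$. Together these give
\[
2c_1(\Fr^e_*\cO(D))=q^{n-1}\bigl(2D+(q-1)K_W\bigr).
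\]
So $K_W+\frac{2q}{q-1}P$ is $\Q$-linearly equivalent to an effective divisor. Applying this to $(1-\eta)P$ for small $\eta>0$, we see that $K_W+2P$ is big.

(2) Let $x\neq y$ be points of a suitable open set, and let $\mathfrak a$ be $\mathfrak m_x^2$ or $\mathfrak m_x\mathfrak m_y$. The Seshadri constant of $P$ at the two points together is greater than $n$. So for large $q$ the sections of $K_W+\lfloor qP\rfloor$ generate $2nq$-jets at $x$, and $nq$-jets at $x$ and $y$ simultaneously. Hence $H^0(K_U+qQ)$ surjects onto $\cO/\mathfrak a^{[q]}$. The trace map $\Fr^e_*\cO(K_U+qQ)\to\cO(K_U+Q)$ is surjective and sends $\mathfrak a^{[q]}$ into $\mathfrak a$. Thus $H^0(K_U+Q)$ surjects onto $\cO/\mathfrak a$.
\end{proof}

The next lemma uses the regularity argument of Keeler \cite{Kee08}.

\begin{lemma}\label{poles}
Let $\rho\colon W\to Y$ be a birational morphism of normal projective varieties of dimension $n$, and let $G$ be ample and base point free on $Y$. Let $\Sigma_W$ be the strict transform of a reduced divisor on $Y$, possibly zero. Then $K_W+\Sigma_W+(n+1)\rho^*G$ has a nonzero section which vanishes on no component of $\Sigma_W$.
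\end{lemma}

\begin{proof}
Let $\mathcal G=\rho_*\cO_W(K_W+\Sigma_W)$. The trace map $\Fr^e_*\mathcal G\to\mathcal G$ is surjective at the generic points of $Y$ and of $\rho(\Sigma_W)$. For large $e$ the sheaf $\Fr^e_*\mathcal G\otimes\cO((n+1)G)$ is $0$-regular with respect to $G$, by Serre vanishing. It is therefore globally generated.
\end{proof}

\begin{lemma}\label{derivatives}
Let $s_0,\dots,s_n$ be sections of a line bundle on a smooth variety $U$, such that the $z_j=s_j/s_0$ form a separating transcendence basis. Let $D_0$ be the divisor of $s_0$, and let $R=\operatorname{div}(dz_1\wedge\dots\wedge dz_n)+(n+1)D_0$. If $G$ is an integral divisor supported on $D_0+R$, then
\[
\partial^{[\alpha]}H^0(G)\subseteq H^0\bigl(G+2|\alpha|(nD_0+R)\bigr).
\]
\end{lemma}

\begin{proof}
We work in the local ring $\cO$ of a prime divisor, with \'etale coordinates $y$, and we regard the $s_j$ as elements of $\cO$. The function $w=s_0^{n+1}\det(\partial z/\partial y)$ is regular and is an equation of $R$. Taylor expansion gives $s_j(y+s_0\eta)=s_j+s_0g_j$, where $g_j\in\cO[[\eta]]$ has no constant term. Therefore
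\[
\psi_j(\eta):=s_0\bigl(z_j(y+s_0\eta)-z_j(y)\bigr)=\frac{s_0g_j-s_jg_0}{1+g_0}\in\cO[[\eta]].
\]
The Jacobian determinant of $\psi$ at $\eta=0$ is $v=s_0^{n-1}w$. By the formal implicit function theorem, the equation $\psi(\eta)=v^2\xi$ has a solution $\eta\in v\,\cO[[\xi]]^n$ without constant term.

Put $u=s_0v$, which is an equation of $nD_0+R$. It follows that the displacement $z\mapsto z+u^2\xi$ corresponds to a displacement of $y$ which is divisible by $u$. So the ring homomorphism
\[
f\longmapsto\sum_\alpha u^{2|\alpha|}(\partial^{[\alpha]}f)\,\xi^\alpha
\]
maps $\cO$ to $\cO[[\xi]]$. If $u$ is not a unit, it also sends a uniformizer to a unit multiple of itself. In either case it preserves the bound on poles given by $G$.
\end{proof}

The last lemma is a form of the weak positivity theorem of Patakfalvi \cite{Pat14} and Ejiri \cite{Eji17}. We recall Ejiri's argument, since our varieties are only normal.

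\begin{lemma}\label{positivity}
Let $f\colon W\to Z$ be a surjective morphism of normal projective varieties with $\dim Z>0$, whose geometric generic fiber is normal and integral. Let $\Theta\geqslant0$ be a $\Q$-divisor with $r\Theta$ integral, where $p\nmid r$. Suppose that on the geometric generic fiber the pair is strongly $F$-regular and $r(K_W+\Theta)$ is ample and Cartier. For $r\mid m$, let $\cE_m$ be the reflexive hull of $f_*\cO(m(K_W+\Theta))\otimes\omega_Z^{-m}$ on the smooth locus of $Z$. Let $G$ be very ample on $Z$.

Then there is $m$ such that $m(K_W+\Theta)$ is very ample on the generic fiber and the following holds. For every $\eta>0$ there are $q$ and $0\leqslant b\leqslant\eta q$ such that $\Fr^{e*}\cE_m\otimes\cO(bG)$ is generically generated by global sections.
\end{lemma}

\begin{proof}
For a reflexive sheaf $\cE$, let $t(\cE)$ be the infimum of the numbers $b/q\geqslant0$ such that $\Fr^{e*}\cE\otimes\cO(bG)$ is generically generated. This number is finite. It is subadditive under reflexive tensor products, it does not increase under generically surjective maps, and $t(\Fr^{e*}\cE)=q\,t(\cE)$.

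For $q\equiv1\pmod r$, the trace of the relative Frobenius gives a map $\cE_{q(m-1)+1}\to\Fr^{e*}\cE_m$. At the geometric generic point it is the trace map of the fiber on global sections. For large $m$ the latter is surjective for all such $q$, because the fiber is $F$-pure and $K_W+\Theta$ is ample on it \cite[Example 3.11]{Eji17}. We also take $m$ so large that $\cE_m\otimes\cE_l\to\cE_{m+l}$ is generically surjective for all multiples $l\geqslant m$ of $r$. Then
\[
q\,t(\cE_m)\leqslant t(\cE_{q(m-1)+1})\leqslant q\,\frac{m-1}{m}\,t(\cE_m)+O(1).
\]
Letting $q\to\infty$ gives $t(\cE_m)=0$.
\end{proof}

\section{Passing to characteristic zero}\label{limits}

Let $K_i$ be infinite fields whose characteristics tend to infinity. Their ultraproduct $K_\infty$ is a field of characteristic zero, and it is algebraically closed if the $K_i$ are.

Any finite collection of varieties, morphisms and divisors over $K_\infty$ is defined over a finitely generated subring $A\subseteq K_\infty$. After inverting one element, $A$ is smooth over $\Z$ and the collection is flat over $A$. Representatives of the generators define homomorphisms $A\to K_i$ for almost all $i$. The base changes along these homomorphisms are the \emph{specializations} of the collection.

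A nonzero element of $A$ has nonzero image in $K_i$ for almost all $i$. Hence every constructible property holds over $K_\infty$ if and only if it holds for almost all specializations, and intersection numbers are preserved. We also use the following three facts.

\begin{enumerate}
\item[(B1)] Geometrically integral subvarieties of bounded degree in a projective space of bounded dimension are the specializations of a subvariety over $K_\infty$. The same is true of hypersurfaces of bounded degree. Indeed, they are defined by boundedly many equations of bounded degree. Prime ideals specialize to prime ideals \cite{vdDS84}, so the components of a divisor over $K_\infty$ correspond bijectively to those of its specializations.

\item[(B2)] Fix finitely many divisors on a smooth projective variety $F_\infty$ of dimension $d$, and very ample divisors $H,H_1,\dots,H_l$ whose span contains them. By the Hodge index theorem, the numerical class of a real combination $D$ of the given divisors is determined by the numbers $D\cdot H_j\cdot H^{d-2}$ and $D\cdot H^{d-1}$ (by the degree, if $d=1$). So for almost all $i$ these divisors satisfy exactly the same numerical relations on $F_i$ as on $F_\infty$.

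\item[(B3)] If a projective pair over $K_\infty$ is klt, then almost all its specializations are geometrically strongly $F$-regular. After localizing $A$, this holds over every closed point of $\operatorname{Spec}A$ by \cite{Tak04}. It then holds over every point of positive characteristic, because strong $F$-regularity of the geometric fibers is an open condition in projective families whose index is prime to $p$ \cite[Corollary 4.21]{PSZ18}.
\end{enumerate}

\begin{thebibliography}{BCHM10}

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito. Successive minima of line bundles. \emph{Adv. Math.} 365 (2020).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[Bir19]{Bir19} C.~Birkar. Anti-pluricanonical systems on Fano varieties. \emph{Ann. of Math.} 190 (2019).

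\bibitem[Bir21]{Bir21} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. \emph{Ann. of Math.} 193 (2021).

\bibitem[BZ16]{BZ16} C.~Birkar and D.-Q.~Zhang. Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs. \emph{Publ. Math. IH\'ES} 123 (2016).

\bibitem[CTW17]{CTW17} P.~Cascini, H.~Tanaka and J.~Witaszek. On log del Pezzo surfaces in large characteristic. \emph{Compos. Math.} 153 (2017).

\bibitem[Eji17]{Eji17} S.~Ejiri. Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers. \emph{J. Algebraic Geom.} 26 (2017).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld. Local positivity of ample line bundles. \emph{J. Differential Geom.} 42 (1995).

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum. Seshadri-exceptional foliations. \emph{Math. Ann.} 325 (2003).

\bibitem[HMX13]{HMX13} C.~Hacon, J.~M\textsuperscript{c}Kernan and C.~Xu. On the birational automorphisms of varieties of general type. \emph{Ann. of Math.} 177 (2013).

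\bibitem[HMX14]{HMX14} C.~Hacon, J.~M\textsuperscript{c}Kernan and C.~Xu. ACC for log canonical thresholds. \emph{Ann. of Math.} 180 (2014).

\bibitem[HW19]{HW19} C.~Hacon and J.~Witaszek. On the rationality of Kawamata log terminal singularities in positive characteristic. \emph{Algebr. Geom.} 6 (2019). arXiv:1706.03204.

\bibitem[HX15a]{HX15a} C.~Hacon and C.~Xu. On the three dimensional minimal model program in positive characteristic. \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem[HX15b]{HX15b} C.~Hacon and C.~Xu. Boundedness of log Calabi--Yau pairs of Fano type. \emph{Math. Res. Lett.} 22 (2015).

\bibitem[Jia26]{Jia26} X.~Jiang. Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic. arXiv:2611.32354.

\bibitem[Kee08]{Kee08} D.~Keeler. Fujita's conjecture and Frobenius amplitude. \emph{Amer. J. Math.} 130 (2008).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

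\bibitem[KM99]{KM99} S.~Keel and J.~M\textsuperscript{c}Kernan. Rational curves on quasi-projective surfaces. \emph{Mem. Amer. Math. Soc.} 140 (1999).

\bibitem[Kol13]{Kol13} J.~Koll\'ar. \emph{Singularities of the minimal model program}. Cambridge University Press, 2013.

\bibitem[Lac24]{Lac24} J.~Lacini. On rank one log del Pezzo surfaces in characteristic different from two and three. \emph{Adv. Math.} 442 (2024).

\bibitem[Liu26]{Liu26} J.~Liu. Boundedness of Fano threefolds in large characteristic, I--III. Preprints, November 2026, as cited in \cite{Jia26}.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. Convex bodies associated to linear series. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem[Luo26]{Luo26} H.~Luo. Effective boundedness of Fano varieties from global $F$-signature. arXiv:2612.27458.

\bibitem[MS14]{MS14} M.~Musta\c{t}\u{a} and K.~Schwede. A Frobenius variant of Seshadri constants. \emph{Math. Ann.} 358 (2014).

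\bibitem[Nak04]{Nak04} N.~Nakayama. \emph{Zariski-decomposition and abundance}. MSJ Memoirs 14, 2004.

\bibitem[Nak05]{Nak05} M.~Nakamaye. Seshadri constants at very general points. \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem[Pat14]{Pat14} Zs.~Patakfalvi. Semi-positivity in positive characteristics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

\bibitem[PSZ18]{PSZ18} Zs.~Patakfalvi, K.~Schwede and W.~Zhang. $F$-singularities in families. \emph{Algebr. Geom.} 5 (2018).

\bibitem[SS10]{SS10} K.~Schwede and K.~Smith. Globally $F$-regular and log Fano varieties. \emph{Adv. Math.} 224 (2010).

\bibitem[Tak04]{Tak04} S.~Takagi. An interpretation of multiplier ideals via tight closure. \emph{J. Algebraic Geom.} 13 (2004).

\bibitem[vdDS84]{vdDS84} L.~van den Dries and K.~Schmidt. Bounds in the theory of polynomial rings over fields. A nonstandard approach. \emph{Invent. Math.} 76 (1984).

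\end{thebibliography}

\end{document}
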